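\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\bbox{\hfill\quad\rule{4pt}{8pt}\bigbreak}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\mac}{\mathcal}
\newcommand{\loc}[1]{G\langle #1\rangle}
\newcommand{\claim}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent\ignorespaces}
\def\LL{,\ldots,}

\title{The genus of graphs with no large Kuratowski sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }

\begin{document}
\maketitle
\begin{abstract}
Robertson and Seymour showed that excluding as minors the 0-, 1-, 2- and 3-sums of $k$ Kuratowski graphs bounds the genus of a graph.
We prove that the best such bound has order $k^4$, and order $k^3$ for connected graphs. The proof is elementary, and it also gives a
polynomial-time algorithm that approximates the Euler genus of any graph within a constant factor.
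\end{abstract}

\section{Introduction}
All our graphs are finite and simple; when we need parallel edges (we never need loops) we speak of a {\em multigraph}.
Connected graphs are non-null. A {\em surface} is a compact 2-manifold with empty boundary, and it may have several components.
A sphere with $h$ handles has {\em genus} $h$ and {\em Euler genus} $2h$, a sphere with $h$ crosscaps has genus and Euler genus $h$,
and for a disconnected surface we add over the components. We write $\eg(G)$ for the least Euler genus of a surface in which $G$
can be drawn. The two measures differ by a factor of at most two, so the orders of magnitude below apply to both.

For $k\ge 1$ and $i\in\{0,1,2\}$, a {\em $(k,i)$-Kuratowski graph} is the union of $k$ graphs, each a copy of $K_5$ or $K_{3,3}$, that have $i$
vertices in common and are otherwise disjoint; when $i=2$, any edge joining the two common vertices is deleted. The
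{\em $(k,3)$-Kuratowski graph} is $K_{3,k}$. Let us call $G$ {\em $k$-free} if it has no $(k,i)$-Kuratowski minor for $i=0,1,2,3$.
All these graphs have large genus when $k$ is large, and Robertson and Seymour~\cite{sums} proved a converse:
\begin{thm}\label{RS}
For each $k\ge 1$, the $k$-free graphs have bounded Euler genus.
\end{thm}

No explicit bound is given in~\cite{sums}. The proof there depends, through~\cite{disjtk}, on the graph minors structure theorem. That theorem is now known
with polynomial bounds, by work of Gorsky, Seweryn and Wiederrecht~\cite{GSW}; but the argument of~\cite{sums} also contains an induction
that squares the bound at each step, and so it is doubly exponential in $k$ even when $G\setminus v$ is planar for some vertex $v$.
When $G\setminus v$ is planar and 3-connected, Fiorini, Kober, Seweryn, Shantanam and Yuditsky~\cite{facecovers} obtained the bound $O(k^4)$ from the
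exclusion of $K_{3,k}$ alone, improving a theorem of B\"ohme and Mohar~\cite{BM}. We know of no earlier polynomial bound for general graphs.
Our main result is:
\begin{thm}\label{main}
There is a constant $c$ such that for all $k,\ell\ge 1$, every $k$-free graph with no $(\ell,0)$-Kuratowski minor has Euler genus at most
$c(\ell-1)k^3$. In particular, every $k$-free graph has Euler genus at most $ck^4$. Moreover, every connected $k$-free graph has Euler genus at most $ck^3$.
\end{thm}
Our value of $c$ is very large, but apart from that, all three bounds are best possible:
\begin{thm}\label{lower}
If $k\ge 8$ and $2\le \ell\le k$, there is a $k$-free graph with $\ell-1$ components and no $(\ell,0)$-Kuratowski minor that has Euler genus at least
$(\ell-1)(k-3)^3/4$.
\end{thm}

The proof of \ref{main} uses neither the structure theorem nor the grid theorem. It shows that, for every graph, the Euler genus is determined
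within a constant factor by three counting conditions on its minors. This has two further consequences.
\begin{thm}\label{witness}
There is a constant $c$ such that every graph $G$ has a minor $H$ with $\eg(H)\ge \eg(G)/c$ and $|E(H)|\le 190\eg(H)$.
\end{thm}
\begin{thm}\label{algorithm}
There are a constant $c$ and a polynomial-time algorithm that, given any graph $G$, finds a drawing of $G$ in a surface of Euler genus at most $c\cdot\eg(G)$.
\end{thm}

For comparison with \ref{witness}, Houdaigoui and Kawarabayashi~\cite{HK} proved that the excluded minors for a surface of Euler genus $g$ have at most
$g^{2+o(1)}$ vertices; we obtain linear size by giving up a constant factor in the genus. For \ref{algorithm}, the best earlier algorithm for general graphs that we know is
due to Kawarabayashi and Sidiropoulos~\cite{KS}, and draws a graph of Euler genus $g$ in a surface of Euler genus $g^{O(1)}$. They left open
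whether a constant factor is possible.

Robertson and Seymour also proved a refinement of \ref{RS}. To {\em split} a vertex is to replace it by two nonadjacent vertices, sharing out its edges between them.
They showed that a graph as in the first sentence of \ref{main} can be drawn in a surface of genus less than $\ell$ after a number of splits bounded in terms of $k$ and $\ell$. For fixed $\ell$, we can make this number polynomial:
\begin{thm}\label{splits}
For each $\ell\ge 1$ there exists $b$ such that, for all $k\ge 1$, every $k$-free graph with no $(\ell,0)$-Kuratowski minor can be converted by at most $bk^6$ splits
into a graph that can be drawn in a surface of genus less than $\ell$.
\end{thm}
Unlike the other results, this one does use theorems from graph minors theory, and we do not claim that its exponent is optimal.

Here is the idea of the proof of \ref{main}. We partition $V(G)$ into connected parts, in such a way that $G$ looks planar near every two adjacent parts.
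We start with the partition into single vertices, and merge parts for as long as this condition and a degree condition allow. When we stop, either there are many
nonplanar subgraphs that overlap very little, or there are few parts. In the second case we draw each part on its own sphere, and join the spheres by a few tubes.

\section{A reformulation}

Following~\cite{disjtk}, we call a subgraph a {\em K-graph} if it is a subdivision of $K_5$ or $K_{3,3}$. Given a set of K-graphs, a vertex is {\em shared} if it belongs to at least two of them.
For $d\in\{1,2\}$, the set is a {\em $d$-packing} if each member contains at most $d$ shared vertices.

Let $\gamma\ge 0$ be a real number. We say that $G$ is {\em $\gamma$-sparse} if every minor $H$ of $G$ satisfies:
\begin{itemize}
\item[{\bf (S1)}] $|E(H)|\le 1000|V(H)|+\gamma$;
\item[{\bf (S2)}] if $H$ has a bipartition $(X,Y)$ and every vertex in $Y$ has degree at least three, then $|Y|\le 1000|X|+\gamma$; and
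\item[{\bf (S3)}] every 2-packing in $H$ has at most $\gamma$ members.
\end{itemize}
Most of the paper is taken up with the next three statements.
\begin{thm}\label{sparsegenus}
There is a constant $c_1>0$ such that every $\gamma$-sparse graph has Euler genus at most $c_1\gamma$.
\end{thm}
\begin{thm}\label{freesparse}
Every connected $k$-free graph is $192k^3$-sparse.
\end{thm}
\begin{thm}\label{genussparse}
Every graph of Euler genus $g$ is $19g$-sparse.
\end{thm}

The first two imply \ref{main}, with $c=192c_1$. Indeed, they give the bound for connected graphs at once; a graph with no $(\ell,0)$-Kuratowski minor has
at most $\ell-1$ nonplanar components; and for a $k$-free graph we may take $\ell=k$. We prove \ref{sparsegenus} in sections \ref{sec:local} and \ref{sec:merge}, and \ref{freesparse} in
section \ref{sec:count}. The third statement is needed only for \ref{witness} and \ref{algorithm}, and is proved in section \ref{sec:approx}.

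Two easy observations will be used several times.
\begin{thm}\label{private}
If a family of sets, each of size at most $d$, has union $X$, then it has a subfamily with at least $|X|/d$ members, each containing an element
that lies in no other member of the subfamily.
\end{thm}
\Proof Take a minimal subfamily with union $X$.~\bbox

\begin{thm}\label{shrink}
In the union of a 2-packing, we can contract edges so that every member becomes a copy of $K_5$ or $K_{3,3}$ with the same shared vertices as before.
\end{thm}
\Proof If a member has a vertex of degree two, the two edges of the member at this vertex have three ends between them, so one of these edges has an end that is not shared.
Contract that end into the other. The member remains a K-graph, and no other member changes. Now repeat.~\bbox

\section{Locally planar partitions}\label{sec:local}

In a drawing of a multigraph, the {\em rotation} at a vertex is the circular order in which the edges leave it. Throughout, a circular order is identified with its reverse.

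\begin{thm}\label{interval}
Let $v$ be a vertex of a multigraph $H$ drawn in a sphere, and let $A,B$ be disjoint connected subgraphs of $H\setminus v$ that together contain all neighbours of $v$.
Then the edges from $v$ to $A$ are consecutive in the rotation at $v$.
\end{thm}
\Proof Otherwise there are edges $e_1,e_2,e_3,e_4$ in this order at $v$, with $e_1,e_3$ going to $A$ and $e_2,e_4$ going to $B$. The cycle formed by $e_1,e_3$
and a path of $A$ is disjoint from $B$, and has vertices of $B$ on both sides. This is impossible, since $B$ is connected.~\bbox

The next lemma says that the rotations at certain vertices can be chosen independently of one another. Arguments of this kind are familiar in
hierarchical and clustered planarity testing (see Lengauer~\cite{lengauer}), and drawings on spheres joined by tubes, as in \ref{tubes} below, are studied by Fulek and T\'oth~\cite{atomic}.

\begin{thm}\label{independent}
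Let $H$ be a planar multigraph, and let $S\subseteq V(H)$ be a stable set such that $H\setminus S$ is connected. For each $s\in S$, let $\sigma_s$ be the rotation at $s$ in
some drawing of $H$ in a sphere (the drawing may depend on $s$). Then $H$ has a drawing in a sphere in which every $s\in S$ has rotation $\sigma_s$.
\end{thm}
\Proof We use induction on $|E(H)|$. We may assume that no member of $S$ is isolated, and that $|S|\ge 2$. Thus $H$ is connected, $|V(H)|\ge 3$, and $H\setminus s$ is connected for each $s\in S$.

Suppose that $H$ is the union of two connected subgraphs $H_1,H_2$, each with an edge, that have just one vertex $v$ in common. Then $v\notin S$, and $H_1\setminus S$ and $H_2\setminus S$ are connected.
We draw $H_1$ and $H_2$ by induction, and join the drawings at $v$, which changes no other rotation. So we may assume that $H$ is 2-connected.

Next, suppose that $H$ is the union of edge-disjoint subgraphs $H_1,H_2$, each with at least two edges, where $V(H_1\cap H_2)=\{u,v\}$. One of them, say $H_1$, has a third vertex.
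By moving everything else into $H_2$, we may assume that $H_1$ consists of one component of $H\setminus\{u,v\}$, together with $u,v$ and the edges joining this component to them.
Since $H$ is 2-connected, $H_1$ still has at least two edges, each $H_i$ contains a path between $u$ and $v$, and $H_2\setminus u$ is connected.
Each $H_i$ has an edge, and hence a vertex not in $S$. Since $H\setminus S$ is connected, it follows that not both of $u,v$ are in $S$; say $v\notin S$.

For $i=1,2$, let $H_i'$ be obtained from $H_i$ by adding a new edge $f_i$ between $u$ and $v$. Then $H_i'$ has fewer edges than $H$, the set $S\cap V(H_i)$ is stable in it, and $H_i'\setminus S$ is connected.
Every drawing of $H$ yields a drawing of $H_i'$, in which $f_i$ follows a path of $H_{3-i}$. So for each $s\in S\cap V(H_i)$ different from $u$, the rotation $\sigma_s$ occurs in a drawing of $H_i'$ in a sphere.
If $u\in S$, then by \ref{interval}, applied to $H_1\setminus\{u,v\}$ and $H_2\setminus u$, we may write
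$$\sigma_u=(a_1\LL a_p,b_1\LL b_q),$$
where the $a_j$ are edges of $H_1$ and the $b_j$ are edges of $H_2$. In that case the rotations $(a_1\LL a_p,f_1)$ and $(f_2,b_1\LL b_q)$ occur at $u$ in drawings of $H_1'$ and $H_2'$ respectively.

By induction, each $H_i'$ has a drawing with all the rotations just listed for it. The first of these gives a drawing of $H_1$ in a closed disc with $u,v$ on the boundary.
Substitute this disc for the edge $f_2$ in the second. There are two ways to do so, differing by a reflection of the disc. Both give rotation $\sigma_s$ at every $s\in S\setminus\{u\}$,
and if $u\in S$ then one of them gives $\sigma_u$ at $u$, as required.

Finally, if there are no such $H_1,H_2$, then $H$ has no parallel edges, and is a triangle or is 3-connected. By Whitney's uniqueness theorem (see~\cite{MT}), each vertex then has the same rotation in all
drawings of $H$ in a sphere, and any drawing will do. That proves \ref{independent}.~\bbox

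By a {\em partition} of $G$ we mean a partition of $V(G)$ into sets, called {\em parts}, each inducing a connected subgraph. Two parts are {\em adjacent} if an edge of $G$ joins them.
This defines a graph on the set of parts, the {\em quotient}, which is a minor of $G$. The {\em degree} of a part is its degree in the quotient, and a part with one vertex is a {\em singleton}.

Let $\mac W$ consist of one part, or of two adjacent parts. We define a multigraph $\loc{\mac W}$ as follows. Start with the subgraph of $G$ induced on the union of $\mac W$.
For each $A\in \mac W$ and each part $C\notin \mac W$ adjacent to $A$, add a new vertex $s_{AC}$, and add all the edges of $G$ between $A$ and $C$, with their ends in $C$ moved to $s_{AC}$.
(So a part adjacent to both members of $\mac W$ gives two new vertices.) We write $\loc{A}$ and $\loc{A,B}$ for short. The partition is {\em locally planar} if
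all the multigraphs $\loc{\mac W}$ are planar.

\begin{thm}\label{singletons}
If a partition is not locally planar, then $\loc{\mac W}$ is nonplanar for some $\mac W$ that contains no singleton.
\end{thm}
\Proof Let $B=\{b\}$ be a singleton. Then $\loc{B}$ is a star, perhaps with parallel edges, and so it is planar. If $A$ is adjacent to $B$, then $\loc{A,B}$ is obtained from $\loc{A}$ by
renaming $s_{AB}$ as $b$, and adding some vertices whose only neighbour is $b$. So it is planar if $\loc{A}$ is. The result follows.~\bbox

\begin{thm}\label{ball}
Let $\mac W$ be as above, and let $\mac N$ be the set of parts that belong to $\mac W$ or are adjacent to a member of $\mac W$. If the union of $\mac N$ induces a planar subgraph of $G$, then $\loc{\mac W}$ is planar.
\end{thm}
\Proof In this planar subgraph, contract each member of $\mac N\setminus \mac W$ to a vertex, keeping parallel edges, and delete all edges with no end in a member of $\mac W$.
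If $|\mac W|=1$, the result is $\loc{\mac W}$. If $\mac W=\{A,B\}$, it remains to split each contracted vertex that has neighbours in both $A$ and $B$, separating its edges to $A$ from its edges to $B$.
By \ref{interval}, this can be done without making crossings.~\bbox

Now we come to the purpose of these definitions.
\begin{thm}\label{tubes}
If $G$ has a locally planar partition with quotient $Q$, then $\eg(G)\le 2|E(Q)|$.
\end{thm}
\Proof Let $A,B$ be adjacent parts, let $E_{AB}$ be the set of edges between them, and draw $\loc{A,B}$ in a sphere. Deleting $E_{AB}$ leaves exactly two components, so
$E_{AB}$ is the edge set of a cycle of the dual. Hence there is a simple closed curve that separates the two components, crosses each edge in $E_{AB}$ once, and otherwise avoids the drawing.
Let $\sigma_{AB}=\sigma_{BA}$ be the circular order of $E_{AB}$ along this curve. Shrinking the side that contains $B$ to a point gives a drawing of $\loc{A}$ with rotation $\sigma_{AB}$ at $s_{AB}$.
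Shrinking the other side instead gives a drawing of $\loc{B}$ with the same rotation at $s_{BA}$.

For a fixed part $A$, the vertices $s_{AB}$ form a stable set in $\loc{A}$, and deleting them leaves the connected graph $G[A]$. So by \ref{independent}, we can draw $\loc{A}$ in a sphere $\Sigma_A$
with rotation $\sigma_{AB}$ at $s_{AB}$ for every $B$ adjacent to $A$. Remove from $\Sigma_A$ a small open disc around each $s_{AB}$. For each edge $AB$ of $Q$, the edges in $E_{AB}$ reach the
boundaries of the holes at $s_{AB}$ and $s_{BA}$ in the same circular order. We identify these two boundaries by a homeomorphism that joins up the two halves of each edge. (We do not require the result to be orientable.)

This gives a drawing of $G$ in a surface. A component of $Q$ with $p$ vertices and $q$ edges gives a component of the surface with Euler characteristic $2p-2q$, and so with Euler genus $2-2p+2q\le 2q$.
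That proves \ref{tubes}.~\bbox

\section{Merging parts}\label{sec:merge}

In view of \ref{tubes}, we must show that a sparse graph has a locally planar partition with a small quotient. First we extend {\bf (S3)} to subgraphs with a larger overlap.
A {\em $d$-system} in $G$ is a list of pairs $(Z_i,X_i)\;(1\le i\le t)$ of subsets of $V(G)$, such that
\begin{itemize}
\item $Z_1\LL Z_t$ are pairwise disjoint, and disjoint from $X_1\cup\cdots\cup X_t$;
\item for each $i$, $G[Z_i]$ is connected, $|X_i|\le d$, and every vertex in $X_i$ has a neighbour in $Z_i$; and
\item for each $i$, $G[Z_i\cup X_i]$ is nonplanar.
\end{itemize}
Define $\lambda_2=1$, and $\lambda_d=2+1000d\lambda_{d-1}$ for $d\ge 3$.

\begin{thm}\label{systems}
For $d\ge 2$, every $d$-system in a $\gamma$-sparse graph has at most $\lambda_d\gamma$ members.
\end{thm}
\Proof If $d=2$, choosing a K-graph in each $G[Z_i\cup X_i]$ gives a 2-packing, and we apply {\bf (S3)}. So let $d\ge 3$, and use induction on $d$.

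Let $X=X_1\cup\cdots\cup X_t$. By \ref{private}, there is a set $I$ of at least $|X|/d$ indices such that for each $i\in I$, some $x_i\in X_i$ lies in no $X_j$ with $j\in I\setminus\{i\}$.
The pairs $(Z_i\cup\{x_i\},X_i\setminus\{x_i\})\;(i\in I)$ form a $(d-1)$-system, and so $|X|\le d\lambda_{d-1}\gamma$.
At most $\gamma$ indices $i$ satisfy $|X_i|\le 2$, by the case $d=2$. For each of the other indices, contract $Z_i$ to a vertex; then {\bf (S2)} shows that there are at most $1000|X|+\gamma$ of them.
Hence $t\le 2\gamma+1000|X|\le \lambda_d\gamma$.~\bbox

For $Z\subseteq V(G)$, let $N(Z)$ be the set of vertices outside $Z$ with a neighbour in $Z$. We say that $Z$ is {\em removable} if $G[Z]$ is connected, $|N(Z)|\le 2$,
and $G[Z\cup N(Z)]$ is planar after the vertices of $N(Z)$ (if there are two) are made adjacent. To {\em remove} $Z$ is to delete it and make the vertices of $N(Z)$ adjacent.
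The result is a minor of $G$. Any drawing of it gives a drawing of $G$ in the same surface, because $Z$ can be put back alongside an edge, next to a vertex, or inside a region, according as $|N(Z)|=2,1$ or $0$.
A graph with no removable set is {\em reduced}.

Let $\Delta=10^8$. A partition is {\em good} if it is locally planar and every part of degree more than $\Delta$ is a singleton. The partition into singletons is good, by \ref{singletons}.
A good partition is {\em maximal} if no good partition can be obtained from it by replacing two adjacent parts by their union.

\begin{thm}\label{maximal}
There is a constant $c_0>0$ with the following property. If $G$ is reduced and $\gamma$-sparse, and $Q$ is the quotient of a maximal good partition of $G$, then $|E(Q)|\le c_0\gamma$.
\end{thm}
\Proof Let $\mac P$ be the partition, and let $n=|V(Q)|$. By {\bf (S1)}, it is enough to prove that $n\le 2\Delta^9\lambda_{2\Delta}\gamma$. So we may assume that $n>10\gamma$, and hence $|E(Q)|\le 1001n$.
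Let $Q_0$ be the subgraph of $Q$ induced on the parts of degree at most $\Delta$. An edge $AB$ of $Q_0$ is {\em light} if at most $\Delta$ other parts are adjacent in $Q$ to $A$ or $B$.

\claim{1}{At least $n/2$ parts are incident with light edges.}
Let $U$ be the set of parts of degree more than $\Delta/2$; thus $|U|\le 4004n/\Delta$. Let $R$ be the set of parts that are not in $U$ and are incident with no light edge.
Every edge of $Q\setminus U$ is light, so all neighbours of members of $R$ are in $U$. By {\bf (S2)}, at most $1000|U|+\gamma$ members of $R$ have degree at least three.

Let $R'$ be the set of members of $R$ with degree at most two, and let $A\in R'$. If $A$ had a neighbour $B$ of degree at most $\Delta$, then $AB$ would be light.
So all neighbours of $A$ are singletons, and $|N(A)|\le 2$. But $A$ is not removable. Consequently, if $|N(A)|\le 1$ then $G[A\cup N(A)]$ contains a K-graph. Also, if
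$A,A'\in R'$ are distinct and $N(A)=N(A')=\{u,v\}$, then $G[A\cup A'\cup \{u,v\}]$ contains a K-graph, since a path through $A'$ can serve as the edge $uv$.

Choose as many disjoint pairs $A,A'$ of this kind as possible. Take one K-graph for each pair, and one for each $A\in R'$ with $|N(A)|\le 1$. These form a 2-packing, so by {\bf (S3)} they
account for at most $2\gamma$ members of $R'$. For the remaining members $A$ of $R'$, the sets $N(A)$ have size two and are all different. They are therefore the edges of a minor of $G$ with at most $|U|$ vertices,
and by {\bf (S1)} there are at most $1000|U|+\gamma$ of them. Altogether,
$$|U|+|R|\le 2001|U|+4\gamma\le n/10+4n/10,$$
and (1) follows.

\claim{2}{For each part $A$ incident with a light edge, there is a pair $(Z_A,X_A)$ that forms a one-member $2\Delta$-system, such that $Z_A$ is a union of parts at distance at most four from $A$ in $Q_0$,
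and $X_A$ is a union of parts not in $Q_0$.}
Let $AB$ be light, and let $\mac P'$ be obtained from $\mac P$ by replacing $A,B$ by $M=A\cup B$. In $\mac P'$, the part $M$ has degree at most $\Delta$, and no other degree has increased.
Since $\mac P'$ is not good, it is not locally planar. By \ref{singletons}, there is a set $\mac W$, consisting of one part or two adjacent parts of $\mac P'$ and containing no singleton,
such that $\loc{\mac W}$ (defined from $\mac P'$) is nonplanar. Let $\mac N\subseteq \mac P'$ be as in \ref{ball}. Then the union of $\mac N$ induces a nonplanar subgraph of $G$.
The members of $\mac W$ have degree at most $\Delta$, so $|\mac N|\le 2\Delta$. Moreover $M\in\mac N$, because otherwise the same multigraph $\loc{\mac W}$ would arise from $\mac P$, which is locally planar.

Let $X_A$ be the union of the members of $\mac N\setminus\{M\}$ that are not in $Q_0$, and let $Z_A$ be the union of all other members of $\mac N$. The parts included in $X_A$ are singletons,
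so $|X_A|\le 2\Delta$, and all members of $\mac W$ are included in $Z_A$. Hence $G[Z_A]$ is connected, and every vertex in $X_A$ has a neighbour in $Z_A$.
In the quotient of $\mac P'$, every member of $\mac N$ is joined to $M$ by a path of length at most three with interior in $\mac W$. So every part of $\mac P$ included in $Z_A$ has
distance at most four from $A$ in $Q_0$. That proves (2).

\bigskip
At most $\Delta^9$ vertices of $Q_0$ are within distance eight of any given one. So by (1), we can greedily choose at least $n/(2\Delta^9)$ parts $A$, each incident with a light edge, and pairwise at distance at least nine in $Q_0$.
By (2), the corresponding pairs $(Z_A,X_A)$ form a $2\Delta$-system. Thus $n\le 2\Delta^9\lambda_{2\Delta}\gamma$, by \ref{systems}. That proves \ref{maximal}.~\bbox

\noindent{\bf Proof of \ref{sparsegenus}.}\ \ Let $G$ be $\gamma$-sparse. By repeatedly removing removable sets we reach a reduced minor $G'$ of $G$, which is $\gamma$-sparse and has the same Euler genus.
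Starting from the partition of $G'$ into singletons, merge adjacent parts, keeping the partition good, until it is maximal. By \ref{tubes} and \ref{maximal}, $\eg(G')\le 2c_0\gamma$. So we may take $c_1=2c_0$.~\bbox

\section{Counting in $k$-free graphs}\label{sec:count}

The goal of this section is \ref{freesparse}. The first lemma is essentially due to Chen, Egawa, Kawarabayashi, Mohar and Ota~\cite{toughness}, and Kostochka and Prince~\cite{KP} proved a sharp form of the second for large $k$.
We include proofs of both, since they are short.

\begin{thm}\label{tripods}
Let $H$ have no $K_{3,k}$ minor, and let $(X,Y)$ be a bipartition of $H$ in which every vertex in $Y$ has degree at least three. Then $|Y|\le k|X|$.
\end{thm}
\Proof We may assume that $|X|\ge 2$, and that all vertices in $Y$ have degree exactly three. We show by induction on $|X|$ that $|Y|\le (k-1)(|X|-2)$. This holds if $Y=\emptyset$, so let $x,x'\in X$ be distinct vertices with a common neighbour.

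Every component of $H\setminus\{x,x'\}$ meets $X$. If there is more than one component, we apply the inductive hypothesis to each of them together with $x,x'$, and add. So we assume that $H\setminus\{x,x'\}$ is connected.
Let $Y_0$ be the set of common neighbours of $x$ and $x'$. Its members have degree one in $H\setminus\{x,x'\}$, so deleting them from that graph leaves a connected graph in which they all have a neighbour.
Hence $H$ has a $K_{3,|Y_0|}$ minor, and $|Y_0|\le k-1$. Deleting $Y_0$ from $H$ and identifying $x$ with $x'$ gives a minor of $H$, and the result follows from the inductive hypothesis applied to this minor.~\bbox

\begin{thm}\label{edges}
If $H$ has no $K_{3,k}$ minor, then $|E(H)|\le 24k|V(H)|$.
\end{thm}
\Proof Otherwise some subgraph, with $n>0$ vertices say, has minimum degree at least $24k$. Put each of its vertices into a set $X$ independently with probability $1/(3k)$, and let $Y$ be the set of its
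other vertices that have at least three neighbours in $X$. Among any $24k$ vertices, the number in $X$ has mean $8$ and variance at most $8$; so by Chebyshev's inequality it is at least three with probability
at least $3/4$. Thus $|Y|$ has expectation at least $(2/3)(3/4)n=n/2$, while $k|X|$ has expectation $n/3$, contrary to \ref{tripods}.~\bbox

\begin{thm}\label{lowdegree}
Let $H$ be a $k$-free graph with $n$ vertices, of which $m$ have degree less than $500$. Then $n\le 2m+8k^2$.
\end{thm}
\Proof Let $W$ be the set of vertices of degree at least $500$. Give each vertex a colour from $\{1,2,3,4\}$, uniformly and independently at random. Let $H_i$ be the subgraph induced on the vertices of colour $i$,
and let $d_i(v)$ be the number of neighbours of $v$ with colour $i$. We say that $v\in V(H)$ is {\em $i$-poor} if it has no neighbour in a nonplanar component of $H_i\setminus v$.
Neither this event nor $d_i(v)$ depends on the colour of $v$.

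\claim{1}{For each $i$, the expected number of $i$-poor vertices in $W$ is at most $n/6$.}
Let $D_v=d_i(v)$ if $v$ is $i$-poor, and $D_v=0$ otherwise. If $v$ is $i$-poor and has colour $i$, and $C$ is the component of $H_i$ containing it, then $C\setminus v$ is planar, and so $|E(C)|\le 4|V(C)|$.
By adding the degrees in all such components, we find that $\sum_{v\in V(H_i)}D_v\le 8|V(H_i)|$. Since $D_v$ is independent of the colour of $v$, taking expectations gives
$\sum_{v\in V(H)}\mathbb{E}(D_v)\le 8n$. So the expected number of $i$-poor vertices with $d_i(v)\ge 60$ is at most $8n/60$.
On the other hand, among any $500$ vertices, the number with colour $i$ has mean $125$ and variance less than $100$. So for $v\in W$, the probability that $d_i(v)<60$ is at most $100/65^2<1/30$.
As $8/60+1/30=1/6$, (1) follows.

\bigskip
Let $Y$ be the set of vertices in $W$ that have colour $4$ and are not $i$-poor for any $i\in\{1,2,3\}$. By (1) and independence, $|Y|$ has expectation at least $(|W|-n/2)/4$.
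For every colouring, $H_1,H_2,H_3$ have fewer than $k$ nonplanar components altogether, since $H$ has no $(k,0)$-Kuratowski minor; and each vertex in $Y$ has neighbours in three of them.
Contracting these components and applying \ref{tripods} shows that $|Y|\le k^2$. Hence $n-m=|W|\le n/2+4k^2$. That proves \ref{lowdegree}.~\bbox

\begin{thm}\label{packings}
Let $H$ be a minor of a connected $k$-free graph. Then every 1-packing in $H$ has at most $3k$ members, and every 2-packing in $H$ has at most $6k^2$ members.
\end{thm}
\Proof Every minor of a connected graph is a subgraph of a connected minor, so we may assume that $H$ is connected.

Take a nonempty 1-packing, and choose a {\em root} vertex in each member, choosing its shared vertex if it has one. Members with different roots are disjoint, so there are $r<k$ different roots.
For each root $x$, let $U_x$ be the union of the members with root $x$. Since $H$ is connected, there are $r-1$ paths, each with its ends in two of the graphs $U_x$ and with no internal vertex in any of them,
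whose union with all the $U_x$ is connected. Call a member {\em spoiled} if one of its non-root vertices is an end of one of these paths; at most $2k$ members are spoiled.
The roots, the paths and the spoiled members together form a connected subgraph, which meets each unspoiled member only in its root. After we contract this subgraph, the unspoiled members
have one vertex in common and are otherwise disjoint. By \ref{shrink} there are fewer than $k$ of them, because $H$ has no $(k,1)$-Kuratowski minor. This gives the first assertion.

Now take a 2-packing, and let $X$ be its set of shared vertices. By \ref{private}, applied to the intersections of the members with $X$, there are at least $|X|/2$ members that form a 1-packing; so $|X|\le 6k$.
The members with at most one vertex in $X$ also form a 1-packing, so there are at most $3k$ of them. Regard each of the others as an edge joining its two vertices in $X$, making a multigraph $F$ with vertex set $X$.

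We claim that every connected subgraph $C$ of $F$ has a vertex of degree less than $k$ in $C$. We may assume that $|V(C)|\ge 2$; choose $x\in V(C)$ such that $C\setminus x$ is connected.
The vertices of $C\setminus x$, with the members corresponding to its edges, form a connected subgraph $T$ of $H\setminus x$. Each member corresponding to an edge of $C$ at $x$ has exactly one vertex in $T$.
After we contract $T$, these members have two vertices in common and are otherwise disjoint. By \ref{shrink} there are fewer than $k$ of them, because $H$ has no $(k,2)$-Kuratowski minor, and the claim holds.

Consequently $|E(F)|\le (k-1)|X|$, and the 2-packing has at most $3k+6k(k-1)\le 6k^2$ members. That proves \ref{packings}.~\bbox

\noindent{\bf Proof of \ref{freesparse}.}\ \ Let $G$ be connected and $k$-free, let $\gamma=192k^3$, and let $H$ be a minor of $G$. Then {\bf (S3)} holds by \ref{packings}.
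For {\bf (S1)}, delete vertices of degree less than $500$ from $H$, one at a time, for as long as possible. What remains has at most $8k^2$ vertices by \ref{lowdegree}, and so at most $192k^3$ edges by \ref{edges}.
Thus $|E(H)|\le 500|V(H)|+\gamma$.

Suppose that {\bf (S2)} fails for some minor $H$ with bipartition $(X,Y)$, and choose these with $|X|$ minimum. We may assume that all vertices in $Y$ have degree exactly three. By minimality, every vertex in $X$ has a neighbour.
Let $F$ be the graph with vertex set $X$ in which two vertices are adjacent if they have a common neighbour in $H$.

\claim{1}{The ends of each edge of $F$ have more than $1000$ common neighbours in $H$, and $F$ is a minor of $H$.}
If the ends of an edge of $F$ had at most $1000$ common neighbours, we could delete these neighbours and identify the two ends. This would give a minor of $H$ violating {\bf (S2)}, contrary to the minimality of $|X|$.
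Since each vertex in $Y$ is a common neighbour for only three edges of $F$, Hall's theorem now lets us assign different common neighbours to the edges of $F$. So $H$ contains a subdivision of $F$, and (1) holds.

\bigskip
Call a three-element subset of $X$ {\em heavy} if it is the set of neighbours of at least three vertices in $Y$, and let $X_0$ be the union of all heavy sets. Each heavy set is one side of a copy of $K_{3,3}$ in $H$,
and the copies for different heavy sets have no common vertex in $Y$. By \ref{private}, at least $|X_0|/3$ of these copies form a 2-packing. So $|X_0|\le 18k^2$, by \ref{packings}.

Let $x\in X\setminus X_0$, and let $x'$ be a neighbour of $x$ in $F$. By (1), $x$ and $x'$ have more than $1000$ common neighbours in $H$, and no three of these have the same third neighbour, since $x\notin X_0$.
So $x$ has degree at least $500$ in $F$. By \ref{lowdegree} applied to $F$, we have $|X|\le 2|X_0|+8k^2\le 44k^2$. But then $|Y|\le 44k^3$ by \ref{tripods}, a contradiction.
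That proves \ref{freesparse}, and completes the proof of \ref{main}.~\bbox

\section{The lower bound}

Our example is built on the standard family of triples with no large sunflower, due to Erd\H{o}s and Rado~\cite{ER}.

\bigskip
\noindent{\bf Proof of \ref{lower}.}\ \ Let $r=k-3$. Let $J$ have vertices $x$, $y_i$, $z_{ij}$ and $w_{ijh}$, for $1\le i,j,h\le r$, where $w_{ijh}$ is adjacent to $x$, $y_i$ and $z_{ij}$, and there are no other edges.
Let $G$ be the disjoint union of $\ell-1$ copies of $J$. Since $G$ is bipartite, Euler's formula gives $|E(G)|\le 2|V(G)|+2\eg(G)$. As $r\ge 5$, it follows that
$$\eg(G)\ge (\ell-1)\left(3r^3/2-(r^3+r^2+r+1)\right)\ge (\ell-1)r^3/4.$$

Every block of $J\setminus x$ is a copy of $K_{2,r}$, so $J\setminus x$ is planar. Hence $G$ has at most $\ell-1$ disjoint K-graphs, and has no $(\ell,0)$- or $(k,0)$-Kuratowski minor.
The other graphs to be excluded are connected, so we need only check that they are not minors of $J$.
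\begin{itemize}
\item A $(k,1)$-Kuratowski graph has $k$ disjoint cycles. But every cycle of $J$ contains one of the $r+1$ vertices $x,y_1\LL y_r$.
\item A $(k,2)$-Kuratowski graph is 2-connected and has $k$ disjoint edges. But for each block of $J$ there exists $i$ such that every edge of the block is incident with one of the $r+2$ vertices $x,y_i,z_{i1}\LL z_{ir}$.
\item The graph $K_{3,k}$ is 3-connected and has $r+6$ vertices. But if we add the edges $xy_1\LL xy_r$ to $J$, the result is built from its subgraphs induced on the sets $\{x,y_i,z_{ij},w_{ij1}\LL w_{ijr}\}$
by pasting along cliques of size at most two. So its 3-connected minors have at most $r+3$ vertices.
\end{itemize}
Thus $G$ is $k$-free. That proves \ref{lower}.~\bbox

We do not know the correct order of magnitude for 3-connected $k$-free graphs. It is at least $k^2$, because $K_{k+2}$ is $k$-free.

\section{Approximating the genus}\label{sec:approx}

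Here we need that the Euler genus of a graph is the sum of the Euler genera of its blocks (see~\cite{miller}, or theorem 4.4.3 of~\cite{MT}).

\bigskip
\noindent{\bf Proof of \ref{genussparse}.}\ \ Let $H$ be a minor of a graph of Euler genus $g$. By taking a connected sum if necessary, we may draw $H$ in a connected surface $\Sigma$ of Euler genus $g$.
Euler's formula gives $|E(H)|\le 3|V(H)|+3g$, and so {\bf (S1)} holds. With $X,Y$ as in {\bf (S2)}, it gives $3|Y|\le |E(H)|\le 2(|X|+|Y|)+2g$. Hence $|Y|\le 2|X|+2g$, and {\bf (S2)} holds.

For {\bf (S3)}, we may assume that $g\ge 1$. The members of a 1-packing are different blocks of its union, so every 1-packing has at most $g$ members.
Take a 2-packing, and let $X$ be its set of shared vertices. By \ref{shrink}, we may assume that every member is a copy of $K_5$ or $K_{3,3}$. By \ref{private} we have $|X|\le 2g$, and at most $g$ members have fewer than two vertices in $X$.
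Let $t$ be the number of other members. We must show that $t\le 18g$, and we may assume that $t>0$.

If $K$ is one of these $t$ members, and $V(K)\cap X=\{u,v\}$, then $K\setminus\{u,v\}$ is connected. Choose a path $P_K$ of $K$ between $u$ and $v$ with at least two edges.
We view these paths as the edges of a multigraph $F$ drawn in $\Sigma$, whose vertices are their ends. A {\em digon} is a region of $F$ that is an open disc with a boundary walk of length two.
Since $\Sigma$ is not a sphere, each digon is bounded by two different parallel edges.

Suppose that $P_K$, with ends $u,v$, has a digon on each side, and let $P_{K'},P_{K''}$ be the other edges of these digons. Then $K'\ne K''$, again since $\Sigma$ is not a sphere. So $P_{K'}\cup P_{K''}$ bounds a closed disc containing $P_K$.
The connected graph $K\setminus\{u,v\}$ meets the interior of this disc and avoids its boundary. Thus the disc contains $P_{K'}$, and all of $K$ except perhaps an edge $uv$. These form a nonplanar graph, a contradiction.

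So if $F$ has $p$ digons, and $q$ other regions that are open discs, then $2p\le t$ and $2p+3q\le 2t$; and hence $p+q\le 5t/6$. All other regions have Euler characteristic at most zero, so
$$2-g\le |V(F)|-t+p+q\le 2g-t/6.$$
Therefore $t\le 18g$. That proves \ref{genussparse}.~\bbox

\noindent{\bf Proof of \ref{witness}.}\ \ We may assume that $G$ is nonplanar. Let $\gamma=\eg(G)/(2c_1)$. By \ref{sparsegenus}, some minor $H$ of $G$ violates one of {\bf (S1)}, {\bf (S2)}, {\bf (S3)}.
\begin{itemize}
\item If it violates {\bf (S1)}, then $\eg(H)\ge |E(H)|/3-|V(H)|\ge |E(H)|/4$.
\item If it violates {\bf (S2)}, we may assume that $|E(H)|=3|Y|$; and then $\eg(H)\ge |Y|/2-|X|\ge |E(H)|/9$.
\item If it violates {\bf (S3)}, we may assume by \ref{shrink} that $H$ is the union of a 2-packing of $t>\gamma$ copies of $K_5$ or $K_{3,3}$. Then $t\le |E(H)|\le 10t$, and $\eg(H)\ge t/19$ by \ref{genussparse}.
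\end{itemize}
In every case $\gamma<|E(H)|\le 190\eg(H)$, so we may take $c=380c_1$.~\bbox

\noindent{\bf Proof of \ref{algorithm}.}\ \ We carry out the construction in the proof of \ref{sparsegenus}, which does not require us to know $\gamma$. A removable set is the vertex set of a component left by deleting at most two vertices,
so we can find one, if there is one, with polynomially many planarity tests. Likewise, polynomially many planarity tests decide whether a partition is good. There are at most $|V(G)|$ removals and merges.
So in polynomial time we obtain a reduced minor $G'$ and a maximal good partition of it, with quotient $Q$ say.

The proofs of \ref{independent} and \ref{tubes} now construct a drawing of $G'$ in a surface of Euler genus at most $2|E(Q)|$. The recursion in \ref{independent} has only linearly many steps: it first breaks $H$ into blocks,
and after that each step divides the number $|E(H)|-2$ into two positive summands. Finally, we put back the removed sets. By \ref{genussparse} and \ref{maximal}, the surface has Euler genus at most $38c_0\eg(G)$.~\bbox

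\section{Splitting vertices}

It remains to deduce \ref{splits} from \ref{main}. A drawing in a surface is {\em $\theta$-representative} if every non-null-homotopic simple closed curve that meets the drawing only in vertices passes through at least $\theta$ of them.
We quote four results.
\begin{itemize}
\item[{\bf (R1)}] If $\theta\ge 3$, and we delete from a $\theta$-representative drawing some vertices that are all incident with one region, the result is $(\theta-2)$-representative (propositions 5.5.7 and 5.5.8 of~\cite{MT}).
\item[{\bf (R2)}] There is an integer $a\ge 1$ such that, for all $h\ge 1$, a graph with an $ah$-representative drawing in a connected surface of Euler genus $h$ has Euler genus $h$.
(Seymour and Thomas~\cite{ST} proved that $O(\log h/\log\log h)$ suffices in place of $ah$.)
\item[{\bf (R3)}] If $H$ can be drawn in a connected surface $\Sigma$ other than the sphere, there exists $\theta$ such that every graph with a $\theta$-representative drawing in $\Sigma$ has an $H$ minor~\cite{GM7}.
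\item[{\bf (R4)}] For each $\ell\ge 1$ there exists $f$ such that every graph with no $(\ell,0)$-Kuratowski minor can be drawn in a surface of genus less than $\ell$ after deleting at most $f$ vertices~\cite{disjtk}.
\end{itemize}
The cutting argument below follows one of Fulek and Kyn\v{c}l~\cite{FK}.

\bigskip
\noindent{\bf Proof of \ref{splits}.}\ \ Let $f$ be as in {\bf (R4)}. In a connected surface of genus $h$ we can draw $h$ disjoint copies of $K_5$. So by {\bf (R3)} there exists $w\ge 3$, depending only on $\ell$, such that for $1\le h<2\ell$,
every graph with a $w$-representative drawing in a connected surface of genus $h$ has $h$ disjoint K-graphs.
Let $G$ be as in the theorem. By \ref{main}, we can draw $G$ in a surface of Euler genus $g\le c\ell k^3$. Put $\theta=(a+8)g+2f+w$.

While the drawing is not $\theta$-representative, choose a curve that shows this, cut the surface along it, splitting the vertices on the curve, and cap the one or two new boundary components with discs.
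This does not increase the Euler genus of the surface. It reduces the sum of $2h-1$, taken over the Euler genera $h$ of the nonspherical components, by at least one. So we stop after at most $2g$ cuts and $2g\theta$ splits,
with a $\theta$-representative drawing of a graph $G'$ in a surface $\Sigma'$. Since $2g\theta\le bk^6$ for some $b$ depending only on $\ell$, it suffices to show that $\Sigma'$ has genus less than $\ell$.

After $j$ cuts, there are at most $2j$ regions such that every vertex made by splitting is incident with one of them. This follows by induction on $j$: at each cut, the regions missed by the curve survive,
the pieces of the other regions are absorbed into the regions containing the new caps, and the new vertices are incident with the latter.
Deleting from $G'$ all vertices made by splitting therefore leaves a subgraph $G_0$ of $G$ whose drawing in $\Sigma'$ is $(ag+2f+w)$-representative, by {\bf (R1)}.

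By {\bf (R4)}, we can delete at most $f$ vertices from $G_0$ to leave a graph of Euler genus less than $2\ell$. Its drawing in $\Sigma'$ is still $ag$-representative, by {\bf (R1)}.
So by {\bf (R2)}, applied in each nonspherical component, and the additivity of Euler genus, $\Sigma'$ has Euler genus less than $2\ell$.
From the choice of $w$, each component of $\Sigma'$ now contains at least as many disjoint K-graphs of $G_0$ as its genus. Since $G$ has no $\ell$ disjoint K-graphs, $\Sigma'$ has genus less than $\ell$. That proves \ref{splits}.~\bbox

A split reduces Euler genus by at most two, so \ref{lower} shows that for $\ell\ge 2$ the exponent in \ref{splits} cannot be less than three. We have not determined the best exponent, and we have no polynomial bound for the dependence of $b$ on $\ell$.

\begin{thebibliography}{99}

\bibitem{BM} T. B\"ohme and B. Mohar, ``Labeled $K_{2,t}$ minors in plane graphs'', {\em J. Combinatorial Theory, Ser. B}, {\bf 84} (2002), 291--300.

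\bibitem{toughness} G. Chen, Y. Egawa, K. Kawarabayashi, B. Mohar and K. Ota, ``Toughness of $K_{a,t}$-minor-free graphs'', {\em Electronic J. Combinatorics} {\bf 18} (2011), P148.

\bibitem{ER} P. Erd\H{o}s and R. Rado, ``Intersection theorems for systems of sets'', {\em J. London Math. Soc.} {\bf 35} (1960), 85--90.

\bibitem{facecovers} S. Fiorini, S. Kober, M. T. Seweryn, A. Shantanam and Y. Yuditsky, ``Face covers and rooted minors in bounded genus graphs'', arXiv:2503.09230.

\bibitem{FK} R. Fulek and J. Kyn\v{c}l, ``The $\mathbb{Z}_2$-genus of Kuratowski minors'', arXiv:1803.05085.

\bibitem{atomic} R. Fulek and C. D. T\'oth, ``Atomic embeddability, clustered planarity, and thickenability'', {\em J. ACM} {\bf 69} (2022).

\bibitem{GSW} M. Gorsky, M. T. Seweryn and S. Wiederrecht, ``Polynomial bounds for the graph minor structure theorem'', arXiv:2504.02532.

\bibitem{HK} S. Houdaigoui and K. Kawarabayashi, ``An almost quadratic bound for the minimal excluded minors for a surface'', arXiv:2604.02796.

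\bibitem{KS} K. Kawarabayashi and A. Sidiropoulos, ``Beyond the Euler characteristic: approximating the genus of general graphs'', arXiv:1412.1792.

\bibitem{KP} A. V. Kostochka and N. Prince, ``Dense graphs have $K_{3,t}$ minors'', {\em Discrete Math.} {\bf 310} (2010), 2637--2654.

\bibitem{lengauer} T. Lengauer, ``Hierarchical planarity testing algorithms'', {\em J. ACM} {\bf 36} (1989), 474--509.

\bibitem{miller} G. L. Miller, ``An additivity theorem for the genus of a graph'', {\em J. Combinatorial Theory, Ser. B}, {\bf 43} (1987), 25--47.

\bibitem{MT} B. Mohar and C. Thomassen, {\em Graphs on Surfaces}, Johns Hopkins University Press, 2001.

\bibitem{GM7} N. Robertson and P. Seymour, ``Graph minors. VII. Disjoint paths on a surface'', {\em J. Combinatorial Theory, Ser. B}, {\bf 45} (1988), 212--254.

\bibitem{disjtk} N. Robertson and P. Seymour, ``Excluding disjoint Kuratowski graphs'', arXiv:2405.05381.

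\bibitem{sums} N. Robertson and P. Seymour, ``Excluding sums of Kuratowski graphs'', arXiv:2405.05384.

\bibitem{ST} P. Seymour and R. Thomas, ``Uniqueness of highly representative surface embeddings'', {\em J. Graph Theory} {\bf 23} (1996), 337--349.

\end{thebibliography}
\end{document}
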